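\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\lap{\triangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rk}{rk}

\title{The Reconstruction Theorem for simple noncommutative surfaces}
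\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the real spectral triples of dimension two whose
$C^*$-algebra is simple, assuming that the spinors have rank two and
that the first local heat coefficients exist. No group action and no
presentation of the algebra is given in advance. We prove that the
Gauss curvature and the Euler characteristic vanish. We then show that
the algebra is Morita equivalent to an irrational noncommutative two
torus, or to a twisted crossed product of one by a finite cyclic
group, and that the Dirac operator is an inner fluctuation of a flat
one. The key point is that holomorphic bundles cannot develop bubbles
on a space which has no points.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec1}

This paper proves a reconstruction theorem for noncommutative
surfaces. From axioms for a geometry of dimension two, and the
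simplicity of the algebra, it recovers the noncommutative two torus
$\T^2_\theta$.

The starting point is the Gauss-Bonnet theorem of Connes and Tretkoff
\cite{CT}. They rescale the flat metric of $\T^2_\theta$ by a Weyl
factor and show that the value $\zeta(0)$ of the spectral zeta function
does not change. Their theorem has been extended to other conformal
structures and metrics \cite{FK,DS,GK} and refined to a local theory of
curvature \cite{CM}; see \cite{CK} for a recent account. In this work
the space is always a torus, so its Euler characteristic is zero.
Moreover the curved geometries are not real spectral triples in the
sense of \cite{C96}: in \cite{CT} the commutators of the Dirac operator
with the right action of the algebra are bounded only after a twist.
This raises two questions:
\begin{itemize}
\item Is there a genuinely noncommutative surface of non-zero Euler
characteristic?
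\item Can such a surface be curved and still be a real spectral triple?
\end{itemize}

For commutative algebras, the axioms of spectral geometry characterize
manifolds \cite{C13}. Far from the commutative case, the classification
results known to us start from a symmetry or from a deformation.
Ergodic actions of tori give twisted group algebras \cite{OPT}, and
those of $SU(2)$ give only algebras of type I \cite{Wa}. The equivariant
real spectral triples on noncommutative tori are listed in \cite{PS,Ve}.
Isospectral deformations are reconstructed from a given torus action in
\cite{Ca}. Hawkins \cite{Ha} found curvature obstructions to deforming a
Riemannian manifold, in the semiclassical limit. The nearest statement
in spirit is an algebraic one, the classification of noncommutative
projective curves by Artin and Stafford \cite{AS}.

We answer both questions without a symmetry and without a deformation
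parameter. We take ``genuinely noncommutative'' to mean that the
$C^*$-algebra is simple.

\begin{thm}\label{thmintro}
-- Let $(\cA,\cH,D,J)$ be a spin surface (Definition~\ref{defsurf})
whose $C^*$-algebra is simple. Then its Gauss curvature and its Euler
characteristic vanish. There is an irrational $\theta$ such that $\cA$
is Morita equivalent to a twisted crossed product of
$C^\infty(\T^2_\theta)$ by a finite cyclic group, possibly trivial, and
$D$ is an inner fluctuation of the flat Dirac operator of that algebra.
\end{thm}

The scope of the theorem should be stated at once. A spin surface
satisfies the conditions of reality, order one, regularity and
finiteness of \cite{C96}. Orientability is not used, and of Poincar\'e
duality we keep only the finite rank of $K_0$. On the other hand we add
two assumptions. The spinors have rank two, and the first local heat
coefficients exist, as they must if curvature is to be defined in the
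manner of \cite{CT,CM}. Closed spin surfaces of every genus, with every
metric, satisfy all these conditions. We prove nothing about spinors of
higher rank or about higher dimensions.

The proof has two ingredients:
\begin{itemize}
\item A compactness theorem for holomorphic subbundles
\item The spectral theory of a flat, non-unitary connection
\end{itemize}
On a Riemann surface, holomorphic maps of bounded energy lose
compactness by bubbling at points \cite{SU}. We show that a bubble
produces a finite dimensional representation of the algebra. So on a
simple surface there are no bubbles, and holomorphic bundles form an
abelian category. For $\T^2_\theta$ itself this last fact is due to
Polishchuk \cite{Po}, by a different method. Together with the index
theorem it forces the curvature to vanish. We then put a holomorphic
connection on a stable bundle, by the argument of Atiyah \cite{At}.
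Its eigenvectors turn out to be invertible, and they are the generators
of the torus.

\section{Preliminaries}\label{prel}

On a closed surface with a metric and a spin structure, the positive
spinors form a line bundle $S$ whose square is the canonical bundle.
The negative spinors form $S^{-1}$, and the Dirac operator is the
Cauchy-Riemann operator $S\to S^{-1}$. As in \cite{CT} we call this
operator $\partial$. It acts on all the powers $S^n$, where
$$
\partial\partial^*-\partial^*\partial=-n\kappa
$$
with $\kappa$ the Gauss curvature. The index of the Dirac operator
twisted by the tangent bundle $S^{-2}$ is the Euler characteristic
$\chi=\frac1{2\pi}\int\kappa$. In this section we extract the same
objects from a spectral triple. The letter $C$ denotes constants which
may change from line to line.

\subsection{Spin surfaces}\hfill\medskip

Let $A$ be a unital $C^*$-algebra with a faithful tracial state $\tau$.
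Let $\cA\subset A$ be a dense unital $*$-subalgebra, stable under
holomorphic functional calculus. We suppose that $A$ acts faithfully by
even operators on a Hilbert space $\cH=\cH^+\oplus\cH^-$ with grading
$\gamma$, and that $D$ is an odd selfadjoint operator with compact
resolvent. We put $\cE^\pm=\cH^\pm\cap\bigcap_j{\rm Dom}\,D^j$.

\begin{defn}\label{defsurf}
-- These data and an antiunitary operator $J$ form a spin surface if the
following conditions hold for all $a,b\in\cA$.
\begin{enumerate}
\item[(i)] {\rm Regularity.} The algebra $\cA$ preserves $\cE^\pm$, the
operator $[D,a]$ is bounded, and both $a$ and $[D,a]$ have bounded
commutators with $|D|$.
\item[(ii)] {\rm Reality and order one.} One has $J^2=-1$, $JD=DJ$,
$J\gamma=-\gamma J$, and $Jb^*J^{-1}$ commutes with $a$ and $[D,a]$. We
write $\xi b=Jb^*J^{-1}\xi$.
\item[(iii)] {\rm Finiteness.} The bimodule $\cE^+$ is a hermitian line
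bundle. That is, it has full $\cA$-valued left and right inner products
$\xi\eta^*$ and $\xi^*\eta$, with $(\xi\eta^*)\zeta=\xi(\eta^*\zeta)$.
The scalar product is
$\langle\xi,\eta\rangle=\tau(\xi\eta^*)=\tau(\eta^*\xi)$.
\item[(iv)] {\rm Heat coefficients.} There are $V>0$, $C>0$ and
$F\in\cA$, independent of $a$, such that
\begin{gather}
\Tr(a^*a\,e^{-tD^2})\le C\,t^{-1}\tau(a^*a)\qquad(0<t\le1),\label{heat0}\\
\lim_{t\to0}t\Tr(a\,e^{-tD^2})=2V\tau(a),\qquad
\lim_{t\to0}\Tr(\gamma a\,e^{-tD^2})=V\tau(Fa).\label{heat1}
\end{gather}
\item[(v)] The group $K_0(A)$ has finite rank.
\end{enumerate}
\end{defn}

For a classical surface, $4\pi V$ is the area and $F=0$. Twisting by a
vector bundle with connection gives an example with matrix
coefficients, in which $F$ is the curvature of that bundle.

\emph{From now on $A$ is simple.} Since $V>0$, the space $\cH$ is
infinite dimensional, and by (iii) so is $A$. Hence $A$ has trivial
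center and no finite dimensional representation.

\subsection{Conformal structure}\hfill\medskip

Let $\cP=\bigoplus_{n\in\Z}\cP_n$ be the graded $*$-algebra with
$\cP_0=\cA$, $\cP_n=(\cE^+)^{\otimes_\cA n}$ and $\cP_{-n}=\cP_n^*$ for
$n>0$. The products of $\cP_1$ with $\cP_{-1}$ are the inner products in
(iii); see \cite{AEE}. This is the algebra of functions on the bundle of
spin frames. We identify $\cP_{-1}$ with $\cE^-$ by $\xi^*=J\xi$.

Extended by zero in non-zero degrees, $\tau$ is a faithful trace on
$\cP$. On matrices we use $\tau$ for the sum of the traces of the
diagonal entries. For homogeneous $x$ we put $\|x\|=\|x^*x\|^{1/2}$,
$\|x\|_2^2=\tau(x^*x)$ and $\|x\|_4^4=\tau((x^*x)^2)$. By fullness and
functional calculus, each $\cP_n$ contains a \emph{frame}, meaning a
finite family $(y_l)$ with $\sum y_ly_l^*=1$. Consequently every right
$\cA$-linear map $\cP_n\to\cP_{n'}$ is left multiplication by an element
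of $\cP_{n'-n}$.

\begin{lem}\label{derlem}
-- The operator $D:\cP_1\to\cP_{-1}$ extends to a derivation $\partial$
of $\cP$, of degree $-2$, with $\tau\circ\partial=0$. Its formal adjoint
is the derivation $\partial^*x=-(\partial(x^*))^*$, which agrees with $D$
on $\cP_{-1}$.
\end{lem}

\proof Put $\partial\xi=D\xi$ for $\xi\in\cP_1$. By (ii), $[D,a]$ acts on
$\cP_1$ as left multiplication by an element $\partial a\in\cP_{-2}$.
Then $\partial$ is a derivation on $\cA$, and the Leibniz rule holds for
products $a\xi$. Since $J^2=-1$, one has $Jx=-x^*$ on $\cP_{-1}$. Thus
$D(\xi^*)=-(\partial\xi)^*$, and the symmetry of $D$ reads
\begin{equation}\label{skew}
\tau(\eta\,\partial\xi)=-\tau(\partial(\eta)\,\xi),\qquad
\xi,\eta\in\cP_1 .
\end{equation}
This gives the Leibniz rule for products $\xi b$, because
$$
\tau(\eta\,\partial(\xi b))=-\tau(b\,\partial(\eta)\xi)
=\tau(\partial(b)\eta\xi)-\tau(\partial(b\eta)\xi)
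=\tau\big(\eta(\xi\,\partial b+\partial(\xi)b)\big).
$$
For $x\in\cP_{-1}$ the expression $\partial(x\eta)-x\,\partial\eta$ is
right linear in $\eta\in\cP_1$. It therefore equals $\partial(x)\eta$ for
a unique $\partial x\in\cP_{-3}$. The Leibniz rule for the products $ax$,
$xa$ and $\xi x$ follows on multiplying on the right by $\eta$. We have
now checked all the defining relations of $\cP$, so $\partial$ extends
to a derivation. By \eqref{skew}, $\tau\circ\partial$ vanishes on
$\cP_2=\cP_1\cP_1$, hence on $\cP$. The last assertion follows.
\endproof

\subsection{Gauss curvature}\hfill\medskip

Let $\cT$ be the algebra of operators on $\cH\otimes\C^N$ generated by
$\gamma$, $M_N(\cA)$ and $[D,M_N(\cA)]$. An even $T\in\cT$ acts on
$\cH^\pm\otimes\C^N$ by elements $T^\pm\in M_N(\cA)$, and we put
$$
\str(T)=V\big(\tau(T^+)-\tau(T^-)\big)=\lim_{t\to0}t\Tr(\gamma Te^{-tD^2}).
$$
The next lemma is the transgression argument of \cite{GS}, in the form
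needed here.

\begin{lem}\label{heatlem}
-- Let $a\in M_N(\cA)$. Let $B,B'\in\cT$ be odd, with $B'$ selfadjoint,
and put $D'=D+B'$. Then, uniformly for $B'$ in a line segment,
$$
\lim_{t\to0}\int_0^t\Tr\big(\gamma a\,e^{-sD'^2}(D'B+BD')\,
e^{-(t-s)D'^2}\big)\,ds=-\str([D',a]B).
$$
\end{lem}

\proof By cyclicity the integrand equals
$-\Tr(\gamma[D',a]e^{-sD'^2}Be^{-(t-s)D'^2})$. Writing the Gaussian as a
Fourier integral and using (i), we get
$$
\|e^{-sD'^2}-e^{-sD^2}\|\le C\sqrt s,\qquad
\|[e^{-sD^2},T]\|\le C_T\sqrt s\quad(T\in\cT).
$$
By \eqref{heat0} and the minimax principle, $e^{-tD^2}$ and $e^{-tD'^2}$
have trace norm $O(t^{-1})$. Writing each as a square, we see that their
difference has trace norm $O(t^{-1/2})$.

One of $s$, $t-s$ is at least $t/2$, and we estimate the corresponding
factor in trace norm. Up to an error $O(t^{-1/2})$ we may then replace
$D'$ by $D$ in the exponentials and commute the other exponential with
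its neighbour. The integrand becomes $-\Tr(\gamma[D',a]Be^{-tD^2})$ for
$s\le t/2$, and $\Tr(\gamma B[D',a]e^{-tD^2})$ for $s>t/2$. Since $\tau$
is a trace on $\cP$, one has $\str(B[D',a])=-\str([D',a]B)$, which gives
the result. \endproof

\begin{lem}\label{curvlem}
-- There is a real number $\kappa$ such that
\begin{equation}\label{curv}
(\partial\partial^*-\partial^*\partial)x=[F,x]-\kappa n\,x,\qquad x\in\cP_n .
\end{equation}
\end{lem}

\proof The operator $Y=\partial\partial^*-\partial^*\partial$ is a
symmetric derivation of degree zero. By \eqref{heat1}, $F=F^*$. For
$a,b\in\cA$, Duhamel's formula gives
$$
\Tr(\gamma[a,b]e^{-tD^2})=\int_0^t\Tr\big(\gamma a\,e^{-sD^2}[D^2,b]\,
e^{-(t-s)D^2}\big)\,ds .
$$
Apply Lemma~\ref{heatlem} with $B=[D,b]$ and $B'=0$. We obtain
$$
\tau(F[a,b])=-\tau(\partial^*a\,\partial b-\partial a\,\partial^*b)
=-\tau(a\,Yb).
$$
Hence $Yb=[F,b]$. The derivation $Y-\ad F$ thus acts on $\cP_1$ as a
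bimodule map, that is, by a central element of $\cA$. This element is a
real scalar $-\kappa$, and \eqref{curv} follows from the Leibniz rule.
\endproof

We call $\kappa$ the \emph{Gauss curvature} of the surface.

\subsection{Holomorphic bundles}\hfill\medskip

Given two finite lists of integers $\nu,\nu'$, we say that a matrix has
degree $n$ if its $(i,j)$ entry lies in $\cP_{n+\nu'_i-\nu_j}$. A
\emph{bundle} is a pair $E=(\nu,p)$, where $p$ is a projection of degree
zero for the lists $\nu,\nu$. We let $\Hom_n(E,E')$ be the space of
matrices $x$ of degree $n$ with $x=p'xp$. The elements of $\Hom_0$ are
called maps. The trivial bundle is $\cO=((0),1)$. The shift $E(m)$ is
obtained by adding $m$ to each $\nu_i$, so that
$\Hom_n(E,E'(m))=\Hom_{n+m}(E,E')$.

Using frames, one sees that every bundle is isomorphic to one with
$\nu=0$. So bundles represent the finitely generated projective modules,
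and $\Hom_0(E,E)$ is stable under holomorphic functional calculus.

On $\Hom_n(E,E')$ we write $\partial$ and $\partial^*$ for the
compressions $x\mapsto p'\partial(x)p$ and $x\mapsto p'\partial^*(x)p$ of
the entrywise derivations. They are formal adjoints and obey the Leibniz
rule for composition. From \eqref{curv},
\begin{equation}\label{curvE}
(\partial\partial^*-\partial^*\partial)x=F_{E'}x-xF_E-\kappa n\,x,\qquad
F_E=p\big(F-\kappa\nu+[\partial p,\partial^*p]\big)p .
\end{equation}
In the formula for $F_E$, $\nu$ is a diagonal matrix and the derivatives
of $p$ are entrywise. We put $\rk E=\tau(p)$ and $\deg E=\tau(F_E)$. Then
\begin{equation}\label{shift}
\deg E(m)=\deg E-\kappa m\rk E .
\end{equation}

An element $x$ is \emph{holomorphic} if $\partial x=0$. A projection
$q\in\Hom_0(E,E)$ is itself a bundle, as is $q^\perp=p-q$. We call $q$ a
\emph{subbundle} if $q^\perp\partial q=0$, or equivalently if
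$\partial(q)q=0$. In that case $q^\perp$ plays the role of the quotient.

\begin{lem}\label{deglem}
-- Isomorphic bundles have the same rank and degree. For a subbundle $q$
of $E$,
\begin{equation}\label{degq}
\deg q=\tau(F_Eq)-\|\partial q\|_2^2,\qquad \deg q+\deg q^\perp=\deg E .
\end{equation}
\end{lem}

\proof By polar decomposition, isomorphic bundles are related by a
unitary map $v:E\to E'$. Since $\partial(v^*)=-v^*\partial(v)v^*$, one has
$\|\partial^*v\|_2=\|\partial v\|_2$. Pairing \eqref{curvE} with $v$ gives
$\deg E'=\deg E$.

Compressing in two steps gives $F_q=q(F_E+[\partial q,\partial^*q])q$,
and likewise for $q^\perp$. Both formulas now follow from
$\partial^*q=-(\partial q)^*$ and $\partial q=q\,\partial(q)\,q^\perp$.
\endproof

Let $\ind E$ be the index of $\partial:\Hom_1(\cO,E)\to\Hom_{-1}(\cO,E)$,
that is, of $D$ twisted by $E$. The \emph{Euler characteristic} is
$\chi=\ind\cO(-2)-\ind\cO$. Proposition~\ref{indprop} will give the
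Gauss-Bonnet formula $\chi=2V\kappa$.

\subsection{Flat spectral triples}\hfill\medskip

Let $G$ be the group of pairs $(\rho,\beta)\in U(1)\times\C$ with product
$$
(\rho_1,\beta_1)(\rho_2,\beta_2)=(\rho_1\rho_2,\ \beta_1+\rho_1^2\beta_2).
$$
It acts on the plane by $w\mapsto\rho^2w+\beta$, and is the spin double
cover of the group of rigid motions. Let $\Gamma\subset G$ be a discrete
cocompact subgroup and $\omega$ a unitary $2$-cocycle on $\Gamma$. We
denote by $\cS=\cS(\Gamma,\omega)$ the algebra of series $\sum a_gu_g$
with $a_g$ rapidly decreasing in $|\beta_g|$. Here the $u_g$ are
unitaries with $u_gu_h=\omega(g,h)u_{gh}$.

The subgroup $\Gamma_0=\ker\rho$ is a lattice in $\C$, so its algebra is
some $C^\infty(\T^2_\theta)$. The algebra $\cS$ is a twisted crossed
product of it by the finite cyclic group $\rho(\Gamma)$.

Adjoin to $\cS$ a unitary $z$ of degree one with
$zu_gz^{-1}=\rho_gu_g$, and define a derivation by
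\begin{equation}\label{flat}
\partial_0(u_gz^j)=\beta_g\,z^{-2}u_gz^j .
\end{equation}
The \emph{flat triple} acts on the $L^2$ completion of
$\cS z\oplus\cS z^{-1}$. Its Dirac operator is $\partial_0$ on the first
summand and $\partial_0^*$ on the second, and $Jx=\pm x^*$ on
$\cS z^{\pm1}$. On either summand,
$\Tr(ae^{-tD^2})=\tau(a)\sum_ge^{-t|\beta_g|^2}$. One checks directly
that (i)--(iv) hold, with $F=0$ and $\kappa=0$. When $\rho=1$ this is
the usual triple of $\T^2_\theta$.

Now take a projection $e\in M_N(\cS)$ and an element
$\alpha\in eM_N(\cS z^{-2})e$. The algebra $eM_N(\cS)e$ acts on the
completions of $eM_N(\cS z^{\pm1})e$, and we replace $\partial_0$ by
\begin{equation}\label{fluct}
x\mapsto e\,\partial_0(x)\,e+[\alpha,x].
\end{equation}
The result is the \emph{inner fluctuation} of the flat triple, in the
sense of \cite{C96}, by the module $e\cS^N$ with a hermitian connection.

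\section{Statement of the theorem}\label{sec2}

The precise form of Theorem~\ref{thmintro} is the following.

\begin{thm}\label{thmmain}
-- Let $(\cA,\cH,D,J)$ be a spin surface with $A$ simple. Then $\kappa=0$
and $\chi=0$. Moreover there are $\Gamma$, $\omega$, $e$, $\alpha$ as
above, with $\theta$ irrational and $e$ full, such that
$(\cA,\cH,D,J,\gamma)$ is unitarily equivalent to the inner fluctuation
\eqref{fluct} of the flat triple of $\cS(\Gamma,\omega)$.
\end{thm}

\subsection{Main technical Lemma}\hfill\medskip

\begin{lem}\label{main}
-- Under the hypotheses of Theorem~\ref{thmmain}:
\begin{enumerate}
\item[(a)] $\kappa=0$.
\item[(b)] There are a non-zero bundle $E$ and an integer $m\ge1$ with the
following property. The space of holomorphic maps $E\to E(j)$ is zero if
$m$ does not divide $j$, and is spanned by an isomorphism if it does.
\end{enumerate}
\end{lem}

This lemma is proved in \S\S\ref{sec3}--\ref{sec5}. Here we deduce the
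theorem from it. We also use the elliptic estimates of
Proposition~\ref{ellprop}, whose proof depends only on \S\ref{prel}. The
Sobolev norms defined there are written $\|\cdot\|_{(j)}$.

\subsection{Result in terms of eigenvectors}\hfill\medskip

Put $\cF=E\oplus E(1)\oplus\dots\oplus E(m-1)$ and
$\cQ_n=\Hom_n(\cF,\cF)$. We work in the graded $*$-algebra
$\cQ=\bigoplus\cQ_n$, and write $\cB=\cQ_0$. The norm closure of $\cB$ is
Morita equivalent to $A$, so it is simple and infinite dimensional.

By Lemma~\ref{main}, the holomorphic elements of $\cB$ form the algebra
$\C^m$ spanned by the projections $e_j$ on the summands. The identity
maps and the isomorphism $E\to E(m)$ combine into an invertible
holomorphic element $z\in\cQ_1$. The automorphism $\sigma=\Ad z$ permutes
the $e_j$ cyclically. One has $\cQ_n=\cB z^n$, and the holomorphic
elements of $\cQ_n$ are $\C^mz^n$.

\begin{lem}\label{connlem}
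-- There is $\vartheta\in\cQ_2$ such that
$\partial'=\partial^*+\ad\vartheta$ commutes with $\partial$ and satisfies
$\partial'z=0$.
\end{lem}

\proof Since $\kappa=0$, one has $[\partial,\partial^*]=\ad F_\cF$, and
$\tau(F_\cF e_j)=\deg E$ for every $j$. With $\mu=\deg E/\rk E$, the
element $\mu-F_\cF$ is therefore orthogonal to $\C^m$. This space is the
kernel of $\partial^*$ on $\cB$. So there is $\vartheta\in\cQ_2$ with
$\partial\vartheta=\mu-F_\cF$, and then $[\partial,\partial']=0$.

It follows that $\partial'z$ is holomorphic, say $\partial'z=cz^3$ with
$c\in\C^m$. Moreover $\tau(c)=-\frac12\tau(\partial'(z^{-2}))=0$. Hence
$c=\sigma(b)-b$ for some $b\in\C^m$. Since
$[bz^2,z]=(b-\sigma(b))z^3$, it remains to add $bz^2$ to $\vartheta$.
\endproof

On $\cB$ we now have three commuting operators $\sigma$,
$\delta=z^2\partial$ and $\delta'=z^{-2}\partial'$. They satisfy
$\tau\circ\sigma=\tau$, $\tau\circ\delta=\tau\circ\delta'=0$ and
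\begin{equation}\label{twisted}
\delta(xy)=\delta(x)y+\sigma^2(x)\delta(y),\qquad
\delta'(xy)=\delta'(x)y+\sigma^{-2}(x)\delta'(y).
\end{equation}

\begin{lem}\label{grouplem}
-- There are a discrete subgroup $\Gamma\subset G$, with $\rho(\Gamma)$
finite, and invertible elements $u_g\in\cB$, $g\in\Gamma$, which span a
dense subspace of $L^2(\cB)$ and satisfy
$$
u_gu_h\in\C u_{gh},\qquad\sigma u_g=\rho_gu_g,\qquad
\delta u_g=\beta_gu_g,\qquad\delta'u_g=\beta'_gu_g .
$$
The function $\beta'$ is additive on $\Gamma_0=\ker\rho$, and
$\tau(u_g)=0$ for $g\ne1$.
\end{lem}

\proof The operator $\lap'=\delta\delta'=\partial'\partial$ differs from
$\lap=\partial^*\partial$ by an operator of order one. For large
$\lambda>0$ we therefore have
$(\lap'+\lambda)^{-1}=(\lap+\lambda)^{-1}(1+S)$, with $S$ compact and
$1+S$ invertible.

We use Keldysh's theorem \cite[Theorem V.8.1]{GoK}: if $H$ is selfadjoint
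and belongs to a Schatten class, $S$ is compact, and $H(1+S)$ is
injective, then the root vectors of $H(1+S)$ span a dense subspace. So
the root spaces of $\lap'$ span a dense subspace of $L^2(\cB)$. They are
finite dimensional and contained in $\cB$, and only finitely many
eigenvalues lie in any bounded set.

Split the root spaces into joint generalized eigenspaces $\cB_g$ of
$(\sigma,\delta,\delta')$, indexed by triples $g=(\rho,\beta,\beta')$ with
$\rho\ne0$. Apply \eqref{twisted} on the finite dimensional space
$\cB_g\otimes\cB_h$. It shows that $\cB_g\cB_h\subset\cB_{gh}$, for the
group law
$$
(\rho_1,\beta_1,\beta_1')(\rho_2,\beta_2,\beta_2')
=(\rho_1\rho_2,\ \beta_1+\rho_1^2\beta_2,\ \beta_1'+\rho_1^{-2}\beta_2').
$$

The trace vanishes on $\cB_g$ unless $g$ is the unit $1=(1,0,0)$. We
claim that $\cB_1=\C$. Otherwise the invariant subspace
$\cB_1\cap\ker\tau$ would contain a joint eigenvector. This would be a
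$\sigma$-invariant element of $\C^m$, hence a non-zero scalar, which is
absurd.

Now let $0\ne u\in\cB_g$. By density there is $u'$ in some $\cB_h$ with
$\tau(u'u)\ne0$. Then $h=g^{-1}$, and $u'u$ and $uu'$ are non-zero
scalars. So $u$ is invertible and $\cB_g=\C u$. The triples which occur
form a group $\Gamma$, and we choose $u_g$ spanning $\cB_g$.

The numbers $\rho_g^n$, $n\in\Z$, are eigenvalues of the bounded operator
$\sigma$, so $|\rho_g|=1$. The elliptic estimate
$\|\partial'u\|_2\le C(\|\partial u\|_2+\|u\|_2)$ gives
$|\beta'_g|\le C(1+|\beta_g|)$. Since $\beta_g\beta'_g$ is an eigenvalue of
$\lap'$, only finitely many $g$ have $|\beta_g|$ below a given bound. Thus
the homomorphism $g\mapsto(\rho_g,\beta_g)$ has discrete image in $G$ and
finite kernel. The kernel is also torsion free, so it is trivial.

Finally, $\Gamma$ acts properly on the plane. If it contains a non-trivial
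translation, its rotation parts preserve a non-zero discrete subgroup of
$\C$, and so they are finite in number. If it does not, its motions
commute, so they have a common fixed point and $\Gamma$ is finite. In both
cases $\rho(\Gamma)$ is finite. \endproof

So far $z$ and the $u_g$ are only invertible. Conjugation by an invertible
element $k\in\cB$ replaces $\partial$ by
$\Ad k\circ\partial\circ\Ad k^{-1}=\partial-\ad(\partial(k)k^{-1})$, and
acts likewise on $\partial'$. It thus changes these derivations only by
inner ones.

\begin{lem}\label{unitlem}
-- After multiplying $z$ and the $u_g$ by scalars, and conjugating by an
invertible element of $\cB$, one can assume that $z$ and all the $u_g$ are
unitary.
\end{lem}

\proof Let $\ell$ be the order of $\rho(\Gamma)$. By density
$\sigma^\ell=1$, so $z^\ell$ is central. Then $(z^\ell)^*z^\ell$ is a
scalar, and we rescale $z$ to make it $1$. This only changes $\Gamma$ by a
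dilation. The positive invertible element
$h_0=\sum_{j=0}^{\ell-1}(z^j)^*z^j$ satisfies $z^*h_0z=h_0$. We conjugate
everything by $h_0^{1/2}$ and keep the same notation, with $\partial^*$
the adjoint of the new $\partial$.

Now $z$ is unitary, so $\partial z=0$ implies $\partial^*z=0$. Thus
$\partial'-\partial^*$ is the commutator with an element which commutes
with $z$. Let $\cC\subset\cB$ be the $*$-algebra of $\sigma$-invariant
elements. On $\cC$, the operators $\delta$ and $\delta^*=z^{-2}\partial^*$
are mutually adjoint derivations, and
$$
\delta(x)^*=-\delta^*(x^*),\qquad\delta'=\delta^*+\ad b
$$
for some $b\in\cC$. Averaging over $\sigma$ shows that the $u_g$ with
$g\in\Gamma_0$ span a dense subspace of $L^2(\cC)$. Until the last step of
the proof, $g$ lies in $\Gamma_0$.

From $\langle\delta u_g,u_g\rangle=\langle u_g,\delta^*u_g\rangle$ we get
$|\beta'_g-\bar\beta_g|\le2\|b\|$. Both functions are additive, so
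$\beta'_g=\bar\beta_g$.

\smallskip
\emph{A bound in $L^2$.} For $v\in\C$ let $X_v=v\delta^*+\bar v\delta$. It
is symmetric and of order one. Since $[\delta,\delta^*]=-\ad(\delta b)$,
its commutator with $1+\delta^*\delta$ has order at most one. By Nelson's
commutator theorem \cite[Theorem X.37]{RS}, $X_v$ is essentially
selfadjoint on $\cC$. The operator $X'_v=v\delta'+\bar v\delta$ is a
bounded perturbation of it, and
$$
\|e^{iX'_v}\|\le e^{2|v|\,\|b\|},\qquad
e^{iX'_v}u_g=e^{2i\,{\rm Re}(\bar v\beta_g)}u_g .
$$
Choose a lattice in $\C$ containing $\beta(\Gamma_0)$. Average
$e^{-2i\,{\rm Re}(\bar v\beta_g)}e^{iX'_v}$ over a fundamental domain of
the dual lattice. The result is the rank one operator
$x\mapsto\tau(u_g^{-1}x)u_g/\tau(1)$. Hence
\begin{equation}\label{l2bound}
\|u_g\|_2\,\|u_g^{-1}\|_2\le C,
\end{equation}
with $C$ independent of $g$.

\smallskip
\emph{A bound in norm.} Put $u=u_g$ and $\Phi(c)=u^*cu$ for $c\in\cC$. One
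has $\delta u=\beta_gu$ and $\delta^*u=\bar\beta_gu-[b,u]$. The eigenvalue
cancels when we differentiate $\Phi$:
$$
\delta\Phi(c)=\Phi(\delta c+b^*c)-b^*\Phi(c),\qquad
\delta^*\Phi(c)=\Phi(\delta^*c-cb)+\Phi(c)b .
$$
By iteration,
\begin{equation}\label{sobu}
\|u^*u\|_{(j)}\le C_j\,\|u\|\,\|u\|_2,
\end{equation}
with $C_j$ independent of $g$. Take $j=2$ and use the Sobolev inequality
\eqref{sob}. This gives $\|u\|\le C\|u\|_2$. The same holds for $u^{-1}$,
which is a multiple of $u_{g^{-1}}$. With \eqref{l2bound} we obtain
$\|u_g\|\,\|u_g^{-1}\|\le C$.

\smallskip
\emph{Averaging.} The Fuglede-Kadison determinant
$\det x=\exp(\tau(\log|x|)/\tau(1))$ is multiplicative on invertible
elements \cite{FuK}, and $\|x^{-1}\|^{-1}\le\det x\le\|x\|$. Normalize all
the $u_g$, $g\in\Gamma$, to have determinant one. Then
$u_gu_h=\omega(g,h)u_{gh}$ with $|\omega|=1$, and $\|u_g^{\pm1}\|\le C$ on
$\Gamma_0$.

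By \eqref{sobu}, the averages of $u_g^*u_g$ over large boxes in $\Gamma_0$
are bounded in every Sobolev norm. A subsequence converges to some
$h_1\in\cC$. One has $h_1\ge C^{-2}$ and $u_g^*h_1u_g=h_1$ for
$g\in\Gamma_0$. The finite sum
$$
h=\sum_{g\in\Gamma_0\backslash\Gamma}u_g^*h_1u_g
$$
is positive and invertible. It commutes with $z$, and $u_g^*hu_g=h$ for all
$g\in\Gamma$. Conjugation by $h^{1/2}$ completes the proof. \endproof

\subsection{Proof of Theorem \ref{thmmain}}\hfill\medskip

Lemma~\ref{main} gives $\kappa=0$, and then $\chi=0$ by
Proposition~\ref{indprop}.

Make the conjugation of Lemma~\ref{unitlem}, and call $\partial_0$ the
resulting derivation of $\cQ$. It differs from the original $\partial$ by
an inner derivation, and it is given by \eqref{flat}. The $u_g$ are
unitary and form an orthogonal basis of $L^2(\cB)$, in which
$\partial_0^*\partial_0$ is diagonal with eigenvalues $|\beta_g|^2$. By
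Proposition~\ref{ellprop}, $\cB$ is the intersection of the domains of the
powers of this operator. So $\cB$ consists exactly of the rapidly
decreasing series in the $u_g$. Its norm closure is the twisted group
$C^*$-algebra of the amenable group $\Gamma$.

Suppose that $\Gamma_0$ had rank less than two, or that $\theta$ were
rational. Then $\omega$ would be a coboundary on a subgroup of finite
index. Inducing a character of that subgroup would give a finite
dimensional representation, which is impossible. So $\Gamma$ is cocompact,
$\theta$ is irrational and $\cB=\cS(\Gamma,\omega)$.

Since $A$ is simple, there are $x_1,\dots,x_N\in\Hom_0(\cO,\cF)$ with
$\sum x_i^*x_i$ invertible. Normalizing them gives an isometry
$v\in\Hom_0(\cO,\cF^N)$. The projection $e=vv^*\in M_N(\cB)$ is full. The
map $x\mapsto vxv^*$ is an isomorphism of graded $*$-algebras
$\cP\to eM_N(\cQ)e$ which preserves the trace. Finally
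$$
e\,\partial(vxv^*)\,e=v\,\partial(x)\,v^*+[e\,\partial(v)v^*,\,vxv^*].
$$
So this isomorphism carries $\partial$ to an operator of the form
\eqref{fluct}. Its restriction to $\cP_1\oplus\cP_{-1}$ is the required
equivalence. \qed

\medskip

When the algebra is the torus itself, the rotations disappear.

\begin{cor}\label{cortorus}
-- Let $\theta'$ be irrational. For any spin surface with
$\cA=C^\infty(\T^2_{\theta'})$, the group $\Gamma$ acts on the plane by
translations. Thus $D$ is an inner fluctuation of a Dirac operator with
constant coefficients.
\end{cor}

\proof Suppose that $r\in\Gamma$ has $\rho_r^2\ne1$. Its centralizer fixes
the center of the rotation $r$, so it is finite cyclic. Hence $u_g$
commutes with $u_r$ whenever $g$ commutes with $r$. We can therefore
define a continuous trace $\phi$ on $\cS$ by $\phi(u_gu_ru_g^{-1})=1$, with
$\phi(u_h)=0$ when $h$ is not conjugate to $r$.

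Since $e$ is full, $\phi$ and $\tau$ induce linearly independent traces on
$\cA$. They are continuous for the usual Fr\'echet topology, by the closed
graph theorem. But a continuous trace on $C^\infty(\T^2_{\theta'})$ is a
multiple of $\tau$, because every non-constant monomial is a commutator.
\endproof

\section{Elliptic calculus}\label{sec3}

For a homogeneous matrix $x$ over $\cP$, let $\|x\|_{(j)}$ be the sum of
the norms $\|\cdot\|_2$ of all its entrywise derivatives of order at most
$j$, taken with $\partial$ and $\partial^*$ in any order. By a
\emph{multiplication operator} we mean a finite sum of operators
$x\mapsto axb$, where $a,b$ are matrices over $\cP$. Such an operator is
bounded for each $\|\cdot\|_{(j)}$. Its commutators with $\partial$ and
$\partial^*$ are again multiplication operators.

\begin{prop}\label{ellprop}
-- Let $E,E'$ be bundles and $n\in\Z$.
\begin{enumerate}
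\item[(1)] The space $\Hom_n(E,E')$ is complete for the family of norms
$\|\cdot\|_{(j)}$. Sets bounded for $\|\cdot\|_{(j+1)}$ are precompact for
$\|\cdot\|_{(j)}$.
\item[(2)] Let $\cD$ be the odd operator given by $\partial$ and
$\partial^*$ on $\Hom_n(E,E')\oplus\Hom_{n-2}(E,E')$. It is essentially
selfadjoint, the domain of $\cD^j$ is the completion for
$\|\cdot\|_{(j)}$, and $(1+\cD^2)^{-1}$ is Hilbert-Schmidt. The same holds
if a multiplication operator of degree $-2$ is added to $\partial$, and its
adjoint to $\partial^*$.
\item[(3)] Let $K_\lambda=(\partial^*\partial+\lambda^2)^{-1}$, acting on
$L^2(\cP_n)$. For $\lambda\ge1$ and $a\in\cA$, acting on the left,
\begin{equation}\label{hs}
\|aK_\lambda\|_{HS}\le C\lambda^{-1}\|a\|_2 .
\end{equation}
For $\lambda\ge1$ and $x\in\Hom_n(E,E')$,
\begin{equation}\label{sob}
\|x\|\le C\big(\lambda^{-1}\|x\|_{(2)}+\lambda\|x\|_2\big).
\end{equation}
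\end{enumerate}
\end{prop}

\proof By \eqref{curv}, the letters of a word in $\partial,\partial^*$ can
be reordered modulo terms of lower order. Also
$\|\partial^*x\|_2^2-\|\partial x\|_2^2=O(\|x\|_2^2)$ on each $\cP_n$, so
the leftmost letter can be changed. By induction on $j$, the norm
$\|x\|_{(j)}$ on $\cP_{\pm1}$ is equivalent to
$\|(1+D^2)^{j/2}x\|_2$. This gives (1) and (2) for $D$ itself.

For the general case, choose a frame $(y_l)$ in $\cP_{1-n}$. The map
$\iota x=(xy_l)_l$ embeds $\cP_n\oplus\cP_{n-2}$ isometrically in
$(\cP_1\oplus\cP_{-1})^N$. Both $\iota$ and $\iota^*$ are multiplication
operators. Doing this for each matrix entry, we embed the space of (2) as
the range of an even multiplication operator $\Pi$ which is a projection.
This proves (1). The operator $\iota\cD\iota^*+\Pi^\perp D\Pi^\perp$
commutes with $\Pi$, and differs from a direct sum of copies of $D$ by a
multiplication operator. Such a perturbation is bounded and preserves the
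domain of each $D^j$. This proves (2).

For (3), integrate \eqref{heat0} against $te^{-\lambda^2t}dt$. Since the
left side of \eqref{heat0} decreases with $t$, we get
$\|a(D^2+\lambda^2)^{-1}\|_{HS}\le C\lambda^{-1}\|a\|_2$. The map $\iota$
commutes with $a$. By (2), $(D^2+\lambda^2)\iota K_\lambda$ is bounded
uniformly in $\lambda\ge1$. This gives \eqref{hs}. For $x\in\cP_n$ it
follows that
$$
\|ax\|_2\le C\lambda^{-1}\|a\|_2\,\|(\partial^*\partial+\lambda^2)x\|_2 .
$$
The supremum of the left side over $\|a\|_2\le1$ is $\|x\|$. Applying this
to each matrix entry gives \eqref{sob}. \endproof

In particular $\partial$ is Fredholm, with smooth kernel and cokernel, and
$\|x\|_{(1)}$ is controlled by $\|x\|_2$ together with either
$\|\partial x\|_2$ or $\|\partial^*x\|_2$. By (1) and \eqref{sob}, sets
bounded for $\|\cdot\|_{(2)}$ are precompact in norm.

The next proposition is the local index formula in dimension two.

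\begin{prop}\label{indprop}
-- For every bundle $E$, one has $\ind E=V\deg E$. In particular
$\chi=2V\kappa$.
\end{prop}

\proof Both sides are invariant under isomorphism, so we take $E=(0,p)$
with $p\in M_N(\cA)$. Put $B=-[D,p](2p-1)$ and $D_s=D+sB$. Then
$[D_s,p]=(1-s)[D,p]$. In particular $D_1$ commutes with $p$, and the
McKean-Singer formula gives $\ind E=\Tr(\gamma pe^{-tD_1^2})$ for all
$t>0$. By Duhamel's formula and Lemma~\ref{heatlem},
$$
\lim_{t\to0}\frac d{ds}\Tr(\gamma p\,e^{-tD_s^2})=\str([D_s,p]B)
=-(1-s)\str\big([D,p]^2(2p-1)\big),
$$
uniformly for $0\le s\le1$. The operator $[D,p]^2$ equals
$\partial^*p\,\partial p$ on $\cH^+$ and $\partial p\,\partial^*p$ on
$\cH^-$. Integrating in $s$ and using \eqref{heat1}, we get
$$
\ind E=V\tau(Fp)+V\tau(p[\partial p,\partial^*p])=V\deg E .
$$
The formula for $\chi$ follows from \eqref{shift}. \endproof

\section{Understanding the absence of points}\label{sec4}

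On a classical surface, Ladyzhenskaya's inequality bounds $\|w\|_4^4$ by a
constant times $\|w\|_2^2\|w\|_{(1)}^2$. Functions concentrated near a
point show that the constant cannot be made small. On a simple surface it
can, at the cost of a term of lower order.

\begin{lem}\label{lady}
-- For every $n\in\Z$ and $\varepsilon>0$ there is $C$ such that
$$
\|w\|_4^4\le\varepsilon\,\|w\|_2^2\,\|\partial w\|_2^2+C\|w\|_2^4,
\qquad w\in\cP_n .
$$
\end{lem}

\proof Otherwise there are $w_j\in\cP_n$ with $\|w_j\|_2=1$ and
$$
\lambda_j^2:=\|w_j\|_4^4>\varepsilon\|\partial w_j\|_2^2+j .
$$
Put $a_j=w_jw_j^*$, so that $\|a_j\|_2=\lambda_j$. Consider the operator
$Q_j=a_jK_{\lambda_j}$ on $L^2(\cP_n)$. It has three properties.

First, $\|Q_j\|_{HS}\le C$, by \eqref{hs}.

Second, $Q_j$ has the same spectral radius as the positive operator
$K_{\lambda_j}^{1/2}a_jK_{\lambda_j}^{1/2}$. Therefore
$$
\|Q_j\|\ge\frac{\langle a_jw_j,w_j\rangle}{\|\partial w_j\|_2^2+\lambda_j^2}
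=\frac{\lambda_j^2}{\|\partial w_j\|_2^2+\lambda_j^2}
\ge c:=\frac\varepsilon{1+\varepsilon}.
$$

Third, let $R_b$ be right multiplication by $b\in\cA$. It commutes with
$a_j$, and $[\partial^*\partial,R_b]$ has order one. So
$$
[Q_j,R_b]=-Q_j\,[\partial^*\partial,R_b]\,K_{\lambda_j}
$$
has norm $O(1/\lambda_j)$.

The positive operators $T_j=Q_j^*Q_j$ thus have bounded trace and norm at
least $c^2$, and $\|[T_j,R_b]\|\to0$ for all $b$. The number of eigenvalues
of $T_j$ above $c^2/2$ is bounded. After passing to a subsequence, there
is a fixed open interval in $[c^2/2,c^2]$ which contains no eigenvalue of
any $T_j$. Let $\Pi_j$ be the spectral projection of $T_j$ for the part of
the spectrum above this interval. Along a further subsequence, $\Pi_j$ has
constant rank $r\ge1$.

Since $\Pi_j$ is a fixed continuous function of $T_j$, one has
$\|[\Pi_j,R_b]\|\to0$. Identify the range of $\Pi_j$ with $\C^r$, and take
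the limit of $\Pi_jR_b\Pi_j$ along an ultrafilter. This defines a unital
$*$-antihomomorphism $A\to M_r(\C)$. Its transpose is a finite dimensional
representation of $A$, a contradiction. \endproof

\begin{prop}\label{compact}
-- Let $E$ be a bundle and $d\in\R$. The subbundles of $E$ of degree at
least $d$ form a precompact set for the operator norm. Only finitely many
ranks and degrees occur among them.
\end{prop}

\proof Let $q$ be such a subbundle, and put $w=\partial q$ and
$L=\partial^*w$. By \eqref{degq}, $\|w\|_2$ is bounded independently of
$q$. Applying $\partial^*$ to the relations $q^\perp w=0$ and $wq=0$ gives
$$
q^\perp L=-w^*w,\qquad Lq=ww^* .
$$
By \eqref{curvE}, $L^*=\partial\partial^*q=L+[F_E,q]$. This determines the
remaining block $qLq^\perp$ of $L$, and we find
$$
\|w\|_{(1)}\le C(\|L\|_2+\|w\|_2)\le C(1+\|w\|_4^2).
$$
On the other hand, apply Lemma~\ref{lady} to the entries of $w$. For every
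$\varepsilon>0$ it gives
$\|w\|_4^4\le\varepsilon\|w\|_{(1)}^2+C_\varepsilon$. For small
$\varepsilon$ the two inequalities bound $\|w\|_{(1)}$, and hence
$\|q\|_{(2)}$. So the set is precompact in norm. Projections at distance
less than one are isomorphic, and Lemma~\ref{deglem} gives the last
assertion. \endproof

The following consequence is false on every classical surface, where a
holomorphic map can vanish at a point.

\begin{prop}\label{closed}
-- Let $x:E\to E'$ be a holomorphic map. Then $0$ is not an accumulation
point of the spectrum of $x^*x$. The kernel projection $q$ and the range
projection $q'$ of $x$ are subbundles of $E$ and $E'$, and $x$ is an
isomorphism from $q^\perp$ to $q'$.
\end{prop}

\proof Suppose first that the assertion on the spectrum holds. Then $q$ and
$q'$ are smooth, by holomorphic functional calculus, and $x:q^\perp\to q'$
is invertible. Differentiating $xq=0$ gives $x\,\partial q=0$, hence
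$q^\perp\partial q=0$. Differentiating $q'x=x$ gives $\partial(q')x=0$,
hence $\partial(q')q'=0$. So both are subbundles.

This applies to the left invertible holomorphic map
$(1,sx):E\to E\oplus E'$, for any $s>0$. Its range $q_s$, the graph of
$sx$, is a subbundle isomorphic to $E$. Thus $\deg q_s=\deg E$ for all $s$.
By Proposition~\ref{compact} the $q_s$ form a precompact set, and so do
their upper left corners $(1+s^2x^*x)^{-1}$. As $s\to\infty$, the functions
$(1+s^2t)^{-1}$ converge pointwise to the characteristic function of
$\{0\}$. Along a subsequence they must converge uniformly on the spectrum
of $x^*x$. So $0$ is not an accumulation point of that spectrum. \endproof

\section{Proof of the main Lemma}\label{sec5}

\subsection{Vanishing of the curvature}\hfill\medskip

Suppose that $\kappa\ne0$. By Proposition~\ref{indprop} and \eqref{shift},
every bundle satisfies
$$
V\kappa\rk E=\ind E-\ind E(1)\in\Z .
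$$
So the ranks of bundles form a discrete set.

Call a non-zero bundle \emph{irreducible} if it has no subbundle other than
$0$ and itself. By Proposition~\ref{closed}, a non-zero holomorphic map
between irreducible bundles is an isomorphism. Since ranks are discrete,
$\cO$ has a finite maximal chain of subbundles
$$
0=q_0<q_1<\dots<q_l=1 .
$$
The quotients $E_i=q_i-q_{i-1}$ are irreducible. Indeed, adding $q_{i-1}$
to a subbundle of $E_i$ gives a subbundle of $\cO$.

Take $E=E_1$. Its shifts $E(m)$ are irreducible. By \eqref{shift}, their
degrees are pairwise distinct, and infinitely many of them are positive.
When $\deg E(m)>0$, the index of $E(m)$ is positive. So there is a non-zero
holomorphic element
$$
x\in\Hom_1(\cO,E(m))=\Hom_0(\cO,E(m+1)).
$$
Let $i$ be the first index with $xq_i\ne0$. Since $\partial(q_i)q_i=0$, the
map $xq_i:E_i\to E(m+1)$ is holomorphic. It is non-zero, so it is an
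isomorphism. Thus infinitely many of the distinct numbers $\deg E(m+1)$
belong to the finite set $\{\deg E_1,\dots,\deg E_l\}$. This contradiction
proves part (a).

This argument has not used condition (v). Of the simplicity of $A$ it has
used only that the center is trivial and that there is no finite
dimensional representation.

\subsection{A stable bundle}\hfill\medskip

The slope of a non-zero bundle is $\mu(E)=\deg E/\rk E$. As usual, $E$ is
\emph{stable} if every subbundle other than $0$ and $E$ has smaller slope.

Consider the non-zero subbundles of $\cO$ of slope at least $\mu(\cO)$.
Their degrees are at least $-|\mu(\cO)|$. By Proposition~\ref{compact},
only finitely many ranks and slopes occur among them. Choose one of maximal
slope and, subject to this, of minimal rank. Call it $E$. A subbundle of
$E$ is a subbundle of $\cO$, so $E$ is stable. Since $\kappa=0$, all the
shifts $E(j)$ are stable and have the same slope $\mu$.

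Let $x:E(i)\to E(j)$ be holomorphic and non-zero, with kernel $q$ and range
$q'$. By stability and \eqref{degq},
$$
\mu\le\mu(q^\perp)=\mu(q')\le\mu .
$$
Equality forces $q=0$ and $q'=E(j)$, so $x$ is an isomorphism. In
particular the holomorphic endomorphisms of $E$ form a finite dimensional
division algebra, which is $\C$. Thus the space of holomorphic maps
$E(i)\to E(j)$ is either zero or spanned by an isomorphism.

\subsection{Periodicity}\hfill\medskip

Write $h(E',E'')$ for the dimension of the space of holomorphic maps
$E'\to E''$. Let $I(E',E'')$ be the index of
$\partial:\Hom_0(E',E'')\to\Hom_{-2}(E',E'')$. It is additive in each
variable. It is also invariant under isomorphisms, which change $\partial$
only by a bounded operator. So $I$ is a bilinear form on $K_0(A)$. Taking
adjoints identifies the cokernel of $\partial$ with the holomorphic
elements of $\Hom_2(E'',E')$. Hence
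$$
I(E',E'')=h(E',E'')-h(E'',E'(2)).
$$

Suppose that $h(E,E(j))=0$ for all $j\ne0$. Then
$$
I(E(i),E(j))=\delta_{i,j}-\delta_{i+2,j}.
$$
For $1\le i,j\le N$ this matrix is triangular with unit diagonal. So the
classes of $E(1),\dots,E(N)$ are linearly independent in $K_0(A)$ for every
$N$, which contradicts (v).

The integers $j$ for which $E$ is holomorphically isomorphic to $E(j)$
therefore form a non-zero subgroup $m\Z$ of $\Z$. This proves part (b), and
with it Lemma~\ref{main}. \qed

\end{document}
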